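# The empirical Wasserstein cost in the critical dimension: no logarithm, and the limit law in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fournier and Guillin proved that $\mathbb E W_p^p(\mu_n,\mu)\lesssim n^{-1/2}\log n$ in the critical dimension $d=2p$, and asked whether $\log n$ can be replaced by $\sqrt{\log n}$. We show that for every $d\ge3$ the logarithm can be removed altogether, with no regularity assumption on $\mu$. We also remove it from the rate for estimating the transport cost between two measures on $\mathbb R^4$. Finally, we find the limit law of $\sqrt n\,(W_2^2(\mu_n,\nu)-W_2^2(\mu,\nu))$ for all compactly supported $\mu,\nu$ on $\mathbb R^4$. The main tool is a thresholded Haar expansion adapted to the underlying measure.

## 1. Introduction

For finite measures $\alpha,\beta$ of equal mass, let $T_c(\alpha,\beta)$ be the optimal transport cost for the cost function $c$. Write $W_p^p=T_c$ when $c=|x-y|^p$. Let $\mu_n$ be the empirical measure of $n$ independent samples from $\mu$. Lebesgue measure is denoted by $\lambda$ or $|\cdot|$.

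### 1.1 Previous results

**One measure.** Building on [DSS], Fournier and Guillin [FG] proved that, under moment conditions,
$$
\mathbb E W_p^p(\mu_n,\mu)\lesssim\begin{cases}n^{-1/2},&d<2p,\\ n^{-1/2}\log(1+n),&d=2p,\\ n^{-p/d},&d>2p.\end{cases}
$$
The first and third rates are sharp. They ask whether the logarithm can be replaced by its square root, adding that it is "not clear it is feasible in full generality". For $d=2$ the square root is the correct answer [AKT, T].

For $d\ge3$, the best general bound I know of still has the full logarithm; see [F] and [KW]. The logarithm is known to be absent for special measures. In particular, Goldman and Trevisan [GT] proved the following, which we use with $d=4$ and $q=2,4$.

> **(GT)** If $d\ge3$, $q\ge1$ and $\mu$ is uniform on $[0,1]^d$, then $n^{q/d}\,\mathbb E W_q^q(\mu_n,\mu)$ has a finite positive limit.

Let $\kappa$ denote this limit for $d=4$, $q=2$.

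**Two measures.** For quadratic or semiconcave costs in dimension four, the known general bound on $\mathbb E|T_c(\mu_n,\nu_n)-T_c(\mu,\nu)|$ is $O(n^{-1/2}\log n)$ [C+, HSM].

**Limit laws.** Del Barrio and Loubes [dBL] proved central limit theorems centred at $\mathbb EW_2^2(\mu_n,\nu)$. For centring at the population cost, Hundrieser, Klatt, Munk and Staudt [HKMS] obtained general limit laws for $d\le3$. They showed that such laws cannot hold in general for $d\ge5$, and wrote that they "remain a delicate issue for $d=4$". In dimension four the class of all $c$-concave functions is not Donsker, so their method does not apply. They give one example there, built from the uniform law on a cube.

### 1.2 New results

**Theorem 1.** Let $d\ge3$ and $p=d/2$. Let $\mu$ be a probability measure on $\mathbb R^d$, and let $\hat\mu$ be a random probability measure such that, for some $\tau>0$,
$$
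\mathbb E(\hat\mu(A)-\mu(A))^2\le\tau\mu(A)\quad\text{for all Borel }A.\tag{1}
$$
Then
$$
\mathbb E W_p^p(\hat\mu,\mu)\le C_d\sqrt\tau\int_0^\infty t^{p-1}\sqrt{\mu(|x|>t)}\,dt .
$$
In particular, $\mathbb EW_p^p(\mu_n,\mu)\le C_d\,n^{-1/2}$ for every $\mu$ on $[0,1]^d$.

Two-point measures show that this rate is sharp. The integral is finite if $\mu$ has a moment of order greater than $d$. Independence is not needed: (1) holds with $\tau=K/n$ for identically distributed observations whose matrix of pairwise maximal correlations has row sums at most $K$.

**Theorem 2.** Let $\mathcal X\subset[0,1]^4$ be compact, let $\mathcal Y$ be a compact metric space, and let $c:\mathcal X\times\mathcal Y\to[-1,1]$ be continuous. Suppose that for some Borel map $\xi$ with $|\xi|\le1$,
$$
c(x',y)\le c(x,y)+\xi(x,y)\cdot(x'-x)+|x'-x|^2\quad\text{for all }x,x',y.
$$
Then, for all probability measures $\mu$ on $\mathcal X$ and $\nu$ on $\mathcal Y$, and independent samples,
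$$
\mathbb E|T_c(\mu_n,\nu_m)-T_c(\mu,\nu)|\le C(n^{-1/2}+m^{-1/2}),
$$
where $C$ is an absolute constant.

After rescaling, this covers all $C^2$ costs on bounded subsets of $\mathbb R^4$, including $|x-y|^q$ for $q\ge2$.

For the third theorem, put $f_\mu(x)=\lim_{r\to0}\mu(B(x,r))/|B(x,r)|$. This limit exists in $(0,\infty]$ for $\mu$-almost every $x$. It is the density on the absolutely continuous part of $\mu$, and it is $\infty$ on the singular part.

Let $\mathcal S$ be the set of Kantorovich potentials. These are the $\psi\in C(\operatorname{supp}\mu)$ for which some $\psi'\in C(\operatorname{supp}\nu)$ satisfies $\psi(x)+\psi'(y)\le|x-y|^2$ and $\int\psi\,d\mu+\int\psi'\,d\nu=W_2^2(\mu,\nu)$.

**Theorem 3.** Let $\mu,\nu$ be any compactly supported probability measures on $\mathbb R^4$, let $\pi$ be any optimal coupling, and put
$$
b=\kappa\int\big(f_\mu(x)f_\nu(y)\big)^{-1/4}\,d\pi(x,y).
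$$
Then $b<\infty$, the class $\mathcal S$ is $\mu$-Donsker, and
$$
W_2^2(\mu_n,\nu)-W_2^2(\mu,\nu)=\sup_{\psi\in\mathcal S}\int\psi\,d(\mu_n-\mu)+\frac b{\sqrt n}+o_P(n^{-1/2}).
$$
Consequently, with $\mathbb G_\mu$ the $\mu$-Brownian bridge,
$$
\sqrt n\,\big(W_2^2(\mu_n,\nu)-W_2^2(\mu,\nu)\big)\ \Rightarrow\ b+\sup_{\psi\in\mathcal S}\mathbb G_\mu(\psi).
$$

If the potential is unique up to constants, the limit is $N(b,\operatorname{Var}_\mu\psi)$. The case $\mu=\nu$ is included, with $b=\kappa\int\sqrt{f_\mu}\,d\lambda$. The two-sample limit law is not treated here.

### 1.3 Method and credit

The starting point is the idea used for regression by Krebs [Kr], following Kohler [Ko]. One balances the Haar system with respect to the measure at hand and applies a hard threshold, so that no density is needed.

We expand the Kantorovich potential in the Haar system of $\mu$, and use a threshold to remove overloaded cubes. The standard dyadic bound pays $n^{-1/2}$ at each of $\log n$ scales. We show that a coarse scale contributes only to the extent that $\mu$ is non-uniform at that scale. Non-uniformity decreases the Hellinger affinity between $\mu$ and $\lambda$, and the total decrease is at most one.

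Conditional dyadic averages also appear in [DSS]. We borrow Hajłasz's pointwise gradient inequality, the David–Semmes regularisation of stopping times, Minty's parametrisation of monotone maps, and the boundary functionals of [BB, DSS]. A midpoint reduction related to Section 4 appears in [KW].

Lemma 7 is a form of the equality of the boundary and ordinary matching constants. That equality was proved recently [BC]; see also [RM], which treats distinct distributions in the plane. I include a short proof of the form needed here and do not claim the equality as new.

## 2. Haar coefficients for an arbitrary measure

In Sections 2 and 3, $p=d/2>1$ and $C$ depends only on $d$. Let $\mu$ be a probability measure on $Q_0=[0,1)^d$. Let $\mathcal D_j$ be the family of half-open dyadic cubes of side $2^{-j}$. Write $\ell(R)$ for the side of $R$ and $R^+$ for its parent.

For $\mu(R)>0$, let $g_R$ be the $\mu$-average of $g$ on $R$. Then $g_R-g_{R^+}$ is the value on $R$ of the projection of $g$ onto the $\mu$-balanced Haar wavelets of $R^+$.

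Put $m(R)=\mu(R)/|R|$. If $\mu(Q)>0$, call a dyadic cube $R\subset Q$ *$Q$-irregular* when $m(R)\notin[m(Q)/2,\,2m(Q)]$. Define
$$
\theta_Q=\sum_{R\ Q\text{-irregular}}\Big(\frac{\ell(R)}{\ell(Q)}\Big)^{d+p-1},\qquad
\Theta_j(\mu)=\sum_{i\ge j}\ \sum_{Q\in\mathcal D_i,\ \mu(Q)>0}\theta_Q\sqrt{\mu(Q)|Q|}.
$$

**Lemma 4.** $\Theta_0(\mu)\le C$. In particular, $\Theta_j(\mu)\to0$ as $j\to\infty$.

*Proof.* Let $a_j=\sum_{Q\in\mathcal D_j}\sqrt{\mu(Q)|Q|}\in[0,1]$. Fix $Q\in\mathcal D_j$ with $\mu(Q)>0$, and let $w_k(Q)$ be the fraction of its subcubes in $\mathcal D_{j+k}$ that are $Q$-irregular. Over these subcubes, $t_R=m(R)/m(Q)$ has average one. Therefore
$$
1-\operatorname{avg}\sqrt{t_R}=\tfrac12\operatorname{avg}(1-\sqrt{t_R})^2\ge w_k(Q)/25 .
$$
Multiplying by $\sqrt{\mu(Q)|Q|}$ and summing gives
$$
\sum_{Q\in\mathcal D_j}w_k(Q)\sqrt{\mu(Q)|Q|}\le25(a_j-a_{j+k}).
$$
The sum over $j$ telescopes to at most $25k$. Since $\theta_Q=\sum_k2^{-k(p-1)}w_k(Q)$, we obtain $\Theta_0\le25\sum_kk2^{-k(p-1)}<\infty$. ∎

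**Lemma 5.** Let $g$ and $u\ge0$ be bounded Borel functions such that, on a set of full $\mu$-measure,
$$
|g(x)-g(y)|\le|x-y|\,(u(x)+u(y))+|x-y|^p.\tag{2}
$$
If $\mu(R)>0$ and $Q=R^+$, then
$$
|g_R-g_Q|\le C\ell(Q)(u_R+u_Q)+C\theta_Q\,\ell(Q)^p.
$$

*Proof.* Averaging (2) gives the inequality with $1$ in place of $\theta_Q$. This suffices if $R$ is $Q$-irregular, since then $\theta_Q\ge2^{-(d+p-1)}$. Otherwise $\mu(R)\ge2^{-d-1}\mu(Q)$, and it is enough to prove
$$
\inf_{c\in\mathbb R}\int_Q|g-c|\,d\mu\le C\mu(Q)\big(\ell(Q)u_Q+\theta_Q\ell(Q)^p\big).\tag{3}
$$

Fix $\varepsilon>0$. With distances in the sup norm, define the 1-Lipschitz function
$$
\omega(x)=\max\Big\{\varepsilon,\ \sup_{I\ Q\text{-irregular}}\big(3\ell(I)-\operatorname{dist}(x,I)\big)\Big\}.
$$
The maximal dyadic cubes $S\subset Q$ with $\ell(S)\le\inf_S\omega$ form a finite partition $\mathcal P$ of $Q$. It has three properties.

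(a) *No member is $Q$-irregular.* If $I$ is irregular, then $\omega\ge2\ell(I)$ on $I^+$, so $I$ is not maximal.

(b) *If the closures of $S,S'\in\mathcal P$ meet, then $\ell(S')\le4\ell(S)$.* We may assume $S\neq Q$. By maximality, $\omega<2\ell(S)$ somewhere on $S^+$. Hence $\omega\le4\ell(S)$ on the closure of $S$.

(c) *We have*
$$
\sum_{S\in\mathcal P}|S|\ell(S)^{p-1}\le\int_Q\omega^{p-1}d\lambda\le|Q|\big(\varepsilon^{p-1}+C\theta_Q\ell(Q)^{p-1}\big).
$$
Indeed, the term of $\omega$ indexed by $I$ is at most $3\ell(I)$ and is positive on a set of volume at most $7^d|I|$.

Let $G=\sum_{S\in\mathcal P}g_S1_S$, and let $c$ be its Lebesgue average on $Q$. For neighbouring cubes, (2) and (b) give
$$
|g_S-g_{S'}|\le C\big(\ell(S)u_S+\ell(S')u_{S'}+\ell(S)^p\big).
$$
The total variation of $G$ in $Q$ is the sum of these jumps times the areas of the common faces. The Poincaré inequality for functions of bounded variation therefore yields
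$$
\int_Q|G-c|\,d\lambda\le C\ell(Q)\sum_S|S|\big(u_S+\ell(S)^{p-1}\big).
$$
Also, by (2),
$$
\int_Q|g-G|\,d\mu\le C\sum_S\mu(S)\big(\ell(S)u_S+\ell(S)^p\big).
$$
By (a), $\mu(S)$ is within a factor two of $m(Q)|S|$. Hence
$$
\int_Q|g-c|\,d\mu\le C\ell(Q)\Big(\int_Qu\,d\mu+m(Q)\sum_S|S|\ell(S)^{p-1}\Big).
$$
Apply (c) and let $\varepsilon\to0$ to obtain (3). ∎

## 3. Proof of Theorem 1

Assume first that $\mu$ is carried by $Q_0$. By (1), almost surely $\hat\mu$ is carried by $Q_0$ and vanishes on all $\mu$-null dyadic cubes. We omit those cubes from sums. Put $\delta=\hat\mu-\mu$ and define the Haar projection
$$
\hat\mu^J=\sum_{Q\in\mathcal D_J}\hat\mu(Q)\,\mu(\cdot\mid Q).
$$

**Proposition 6.** With $v=\tau2^{Jd}$ and $s=\min(p,2)$,
$$
\mathbb EW_p^p(\hat\mu^J,\mu)\le C2^{-Jp}(v+v^{s/2})+C\sqrt\tau\,\Theta_0(\mu).
$$

*Proof. Step 1: thresholding.* Let $\mathcal O$ consist of the maximal cubes $R$ of levels $1,\dots,J$ with $\hat\mu(R)>2\mu(R)$. Form a probability measure $\sigma$ from $\hat\mu^J$ by replacing its restriction to each $R\in\mathcal O$ by $\hat\mu(R)\mu(\cdot\mid R^+)$.

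For $R\in\mathcal O$ we have $\hat\mu(R)\le2\delta(R)^2/\mu(R)$. Thus (1) gives
$$
\mathbb EW_p^p(\hat\mu^J,\sigma)\le C\sum_{j\le J}2^{-jp}2^{jd}\tau\le C2^{-Jp}v.\tag{4}
$$

*Step 2: duality.* Let $W=W_p^p(\sigma,\mu)$ and $p'=p/(p-1)$. There are continuous $f,g$ on $\overline{Q_0}$ with
$$
W=\int f\,d\sigma-\int g\,d\mu,\qquad g(y)=\max_x\big(f(x)-|x-y|^p\big).
$$
Since $f\le g$, we have $W\le\int g\,d(\sigma-\mu)$.

Let $r(y)$ be the distance from $y$ to the nearest maximiser. It is lower semicontinuous. An optimal coupling pairs $y$ only with maximisers, so $\int r^p\,d\mu\le W$. If $t=|y-y'|$, then
$$
g(y)-g(y')\le(r(y)+t)^p-r(y)^p\le C\big(t\,r(y)^{p-1}+t^p\big).
$$
So $g/C$ satisfies (2) with $u=r^{p-1}$, and $\|u\|_{L^{p'}(\mu)}\le W^{1/p'}$.

*Step 3: expansion.* Let $\mathcal T$ consist of the cubes of levels $1,\dots,J$ contained in no member of $\mathcal O$. Put
$$
Pg=g_{Q_0}+\sum_{R\in\mathcal T}(g_R-g_{R^+})1_R.
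$$
This function equals $g_{R^+}$ on each $R\in\mathcal O$ and $g_Q$ on each $Q\in\mathcal T\cap\mathcal D_J$. Hence $\int g\,d\sigma=\int Pg\,d\hat\mu$, and
$$
\int g\,d(\sigma-\mu)=\sum_{R\in\mathcal T}\delta(R)(g_R-g_{R^+})-\sum_{R\in\mathcal O}\mu(R)(g_R-g_{R^+}).
$$
In both sums the coefficient has modulus $\beta_R\mu(R)$, where $\beta_R=\min\{1,|\delta(R)|/\mu(R)\}$.

Apply Lemma 5, then Hölder's inequality at each level. Conditional expectations contract $L^{p'}(\mu)$, so
$$
W\le CAW^{1/p'}+CB,
$$
where
$$
A=\sum_{j=1}^J2^{-j}\Big(\sum_{R\in\mathcal D_j}\mu(R)\beta_R^p\Big)^{1/p},\qquad B=\sum_{j=1}^J\sum_{R\in\mathcal D_j}|\delta(R)|\,\theta_{R^+}\,\ell(R^+)^p .
$$
Young's inequality gives $W\le C(A^p+B)$.

Since $\ell(R^+)^p=|R^+|^{1/2}$ and $\mathbb E|\delta(R)|\le\sqrt{\tau\mu(R^+)}$, we have $\mathbb EB\le C\sqrt\tau\,\Theta_0(\mu)$. Since $\beta_R^p\le\beta_R^s$, Jensen's inequality and (1) give
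$$
\mathbb E\sum_{R\in\mathcal D_j}\mu(R)\beta_R^p\le(\tau2^{jd})^{s/2}.
$$
By Minkowski's inequality and $s>1$,
$$
(\mathbb EA^p)^{1/p}\le\tau^{s/d}\sum_{j\le J}2^{j(s-1)}\le C2^{-J}v^{s/d}.
$$
Combine these bounds with (4) and the triangle inequality. ∎

If $\tau<1$, choose $J$ with $1\le v<2^d$. Since $W_p^p(\hat\mu,\hat\mu^J)\le C2^{-Jp}\le C\sqrt\tau$, Proposition 6 and Lemma 4 give
$$
\mathbb EW_p^p(\hat\mu,\mu)\le C\sqrt\tau.\tag{5}
$$
For $\tau\ge1$, (5) is trivial.

Now let $\mu$ be general, and put $A_k=\{2^{k-1}\le|x|<2^k\}$ for $k\in\mathbb Z$. Discard the $\mu$-null annuli. On the event $\hat\mu(A_k)\ge\mu(A_k)/2$, let $\hat\mu_k=\hat\mu(\cdot\mid A_k)$. Off this event, let $\hat\mu_k=\mu(\cdot\mid A_k)$. On the event, for $F\subset A_k$,
$$
\hat\mu_k(F)-\mu(F\mid A_k)=\frac{\delta(F)-\mu(F\mid A_k)\,\delta(A_k)}{\hat\mu(A_k)}.
$$
So $\hat\mu_k$ satisfies (1) relative to $\mu(\cdot\mid A_k)$, with parameter $16\tau/\mu(A_k)$.

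On the event, match the mass $\min\{\hat\mu(A_k),\mu(A_k)\}$ inside $A_k$, using an optimal coupling of the conditional laws. Off the event, match nothing there. In either case at most $3|\delta(A_k)|$ of mass remains in $A_k$. Match all remaining mass arbitrarily, using $|x-y|^p\le C(|x|^p+|y|^p)$.

By (1) and (5), the expected cost is at most $C\sum_k2^{kp}\sqrt{\tau\mu(A_k)}$. This is at most a constant times the bound in Theorem 1. ∎

## 4. Proof of Theorem 2

Let $\pi$ be optimal, and let $(\psi,\psi')$ be continuous optimal potentials, each of oscillation at most $2$. For $w=(x,y)$ and $w'=(x',y')$ in $\operatorname{supp}\pi$, put
$$
D(w,w')=c(x,y')-\psi(x)-\psi'(y')\ge0 .
$$
Let $v(w)=2x-\xi(x,y)$ and $\zeta(w)=x+v(w)\in\mathbb R^4$. Then
$$
\begin{aligned}
D(w,w')+D(w',w)&=c(x,y')-c(x',y')+c(x',y)-c(x,y)\\
&\le(x-x')\cdot(v(w)-v(w'))\le\tfrac14|\zeta(w)-\zeta(w')|^2 .
\end{aligned}
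$$

Realise $\mu_n$ and $\nu_m$ as marginals of independent empirical measures $\pi_n,\pi'_m$ of $\pi$. By the gluing lemma, couplings of image measures lift to couplings of the original measures. Therefore
$$
T_c(\mu_n,\nu_m)-T_c(\mu,\nu)=\int\psi\,d(\mu_n-\mu)+\int\psi'\,d(\nu_m-\nu)+T_D(\pi_n,\pi_m'),
$$
and
$$
0\le T_D(\pi_n,\pi'_m)\le\tfrac14W_2^2(\zeta_\#\pi_n,\zeta_\#\pi'_m).
$$
The two integrals have mean zero and variances $O(1/n)$ and $O(1/m)$. The measure $\zeta_\#\pi$ lives in a fixed ball of $\mathbb R^4$, so Theorem 1 and the triangle inequality bound the last term. ∎

## 5. Proof of Theorem 3

### 5.1 Reduction to one measure

The statement is invariant under common translations and dilations. We may thus assume that both supports lie in $(0,1/2)^4$. Choose a proper lower semicontinuous convex $\varphi$ with $\operatorname{supp}\pi\subset\partial\varphi$.

By the theorems of Minty and Moreau, every $z\in\mathbb R^4$ is uniquely $x(z)+y(z)$ with $y(z)\in\partial\varphi(x(z))$. The maps $x,y$ are monotone and 1-Lipschitz. Moreover $y=\nabla e$, where $e(z)=\varphi(x(z))+|y(z)|^2/2$.

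Let $\rho$ be the law of $X+Y$ under $\pi$, with support $Z\subset(0,1)^4$. Then $(x,y)_\#\rho=\pi$, and we take $\mu_n=x_\#\rho_n$. Define
$$
\begin{aligned}
D(z,z')&=2\big[\varphi(x(z))+\varphi^*(y(z'))-x(z)\cdot y(z')\big]\\
&=2\big[e(z)-e(z')-y(z')\cdot(z-z')\big]-|y(z)-y(z')|^2 .
\end{aligned}\tag{6}
$$
This function is nonnegative, locally Lipschitz, and zero on the diagonal. Direct expansion gives
$$
D(z,z')=D(z,w)+D(w,z')+2\,(x(z)-x(w))\cdot(y(w)-y(z')).\tag{7}
$$
In particular,
$$
D(z,z')+D(z',z)=2(x(z)-x(z'))\cdot(y(z)-y(z'))\le\tfrac12|z-z'|^2.\tag{8}
$$

Put $\psi_0=|\cdot|^2-2\varphi$ and $\psi_0'=|\cdot|^2-2\varphi^*$. Then $|x(z)-y(z')|^2=\psi_0(x(z))+\psi_0'(y(z'))+D(z,z')$. As in Section 4,
$$
W_2^2(\mu_n,\nu)-W_2^2(\mu,\nu)=\int\psi_0\,d(\mu_n-\mu)+T_D(\rho_n,\rho).
$$

Fix $z_*\in Z$. For $0\le\eta\le1/2$, let $D^\eta(z,z')=D(z,z')+\eta|z-z'|^2$ and
$$
H^\eta=\{h\in C(Z):\ h(z_*)=0,\ \ h(z)-h(z')\le D^\eta(z,z')\ \text{ on }Z\times Z\}.
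$$
These sets are compact in $C(Z)$. We claim that
$$
\{\psi\circ x:\psi\in\mathcal S\}=\psi_0\circ x+H^0+\mathbb R.
$$
Given optimal $(\psi,\psi')$, the function $h=(\psi-\psi_0)\circ x=-(\psi'-\psi_0')\circ y$ on $Z$ satisfies $h(z)-h(z')\le D(z,z')$. Conversely, by (8) each $h\in H^0$ is constant on the fibres of $x$ and of $y$. So $h=h_1\circ x=h_2\circ y$, and $(\psi_0+h_1,\psi_0'-h_2)$ is an optimal pair. These functions are continuous, because $x$ and $y$ are quotient maps from $Z$ onto the two supports. This proves the claim.

Put $\mathbb G_n=\sqrt n(\rho_n-\rho)$. It remains to prove that $H^0$ is $\rho$-Donsker, that $b<\infty$, and that
$$
\sqrt n\,T_D(\rho_n,\rho)=\sup_{H^0}\mathbb G_n+b+o_P(1).\tag{9}
$$

### 5.2 The Gaussian term

Every $h\in H^{1/2}$ satisfies (2) with $u=0$ and $p=2$. Its Haar expansion gives
$$
\int h\,d(\rho_n-\rho_n^j)=\sum_{i>j}\sum_{R\in\mathcal D_i}(\rho_n-\rho)(R)\,(h_R-h_{R^+}).
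$$
By Lemma 5,
$$
\mathbb E\sup_{h\in H^{1/2}}\Big|\sqrt n\int h\,d(\rho_n-\rho_n^j)\Big|\le C\,\Theta_j(\rho).\tag{10}
$$
The right side tends to zero by Lemma 4. For fixed $j$, the sequence $\sqrt n(\rho_n^j-\rho)$ is finite-dimensional and tight. Hence $\mathbb G_n$ is tight in $C(H^{1/2})$. Thus $H^{1/2}$ is $\rho$-Donsker, and $\mathcal S$ is $\mu$-Donsker.

The compact sets $H^\eta$ decrease to $H^0$ as $\eta\downarrow0$, so they converge in Hausdorff distance. By tightness,
$$
\sup_{H^\eta}\mathbb G_n-\sup_{H^0}\mathbb G_n\to0\quad\text{in probability as }\eta\to0,\text{ uniformly in }n.\tag{11}
$$

### 5.3 The local cost and the formula for $b$

Let $r$ be the density of the absolutely continuous part of $\rho$. At almost every $z_0$, the derivative $A=\nabla y(z_0)$ exists, is symmetric, and satisfies $0\le A\le I$. Put $M(z_0)=A(I-A)$, and write $|a|_M^2=a^{\mathsf T}Ma$. By (6), for each fixed $L$,
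$$
D(z,z')=|z-z'|^2_{M(z_0)}+o(\varepsilon^2)\quad\text{uniformly for }z,z'\in B(z_0,L\varepsilon).\tag{12}
$$
We claim that
$$
\int\sqrt r\,(\det M)^{1/4}\,d\lambda=\int(f_\mu(x)f_\nu(y))^{-1/4}\,d\pi.\tag{13}
$$
The left side is finite, so this also gives $b<\infty$.

Let $E$ be the set where $M$ is defined and $\det M>0$. The fibres of $x$ are convex, being of the form $x_0+\partial\varphi(x_0)$. So the fibre through any point of $E$ is a single point, and $\rho(F)=\mu(x(F))$ for Borel $F\subset E$.

By the area formula, such an $F$ is Lebesgue-null exactly when $x(F)$ is. The same statements hold for $y$. Changing variables gives
$$
r=(f_\mu\circ x)\det(I-A)=(f_\nu\circ y)\det A\quad\text{a.e. on }E.
$$
Thus the part $r1_E\lambda$ of $\rho$ contributes exactly the left side of (13) to the right side.

The rest of $\rho$ is carried by the union of a Lebesgue-null set, $\{\det(I-A)=0\}$ and $\{\det A=0\}$. Each of these has a null image under $x$ or under $y$. On a Lebesgue-null set, $f_\mu=\infty$ holds $\mu$-a.e., and likewise for $\nu$. So the rest contributes zero, which proves (13).

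### 5.4 A cell problem

Let $P$ be an open parallelepiped and $M$ a positive definite matrix. Call continuous functions $(F,G)$ on $\mathbb R^4$ *admissible* if they vanish outside $P$ and $F(z)-G(z')\le|z-z'|_M^2$ everywhere. Define
$$
\mathcal B_{P,M}(\alpha,\beta)=\sup_{(F,G)\text{ admissible}}\Big(\int F\,d\alpha-\int G\,d\beta\Big)\ge0 .
$$
Admissibility implies
$$
F\le\operatorname{dist}_M(\cdot,P^c)^2,\qquad -G\le\operatorname{dist}_M(\cdot,P^c)^2.\tag{14}
$$
So sums of admissible pairs on disjoint parallelepipeds still satisfy the constraint, and $\mathcal B$ is superadditive in $P$. By truncation we may take $|F|,|G|\le\operatorname{diam}_M(P)^2$. Hence $\mathcal B_{P,M}$ is Lipschitz in total variation with that constant. Similarly, by duality, $T_c$ is Lipschitz in total variation with constant $C\|c\|_\infty$.

Let $\Pi_t$ be a Poisson process of intensity $t$. Put
$$
\underline c(P)=\mathbb E\,\mathcal B_{P,I}(\Pi_1,\lambda),\qquad \overline c(P)=\mathbb E\,W_2^2\big(\Pi_1|_P,\ \Pi_1(P)\lambda(\cdot\mid P)\big),
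$$
and let $\kappa_*=\sup_P\underline c(P)/|P|\in[0,\infty]$.

**Lemma 7.** For every $P$, as $L\to\infty$,
$$
\underline c(LP)/|LP|\to\kappa_*,\qquad\limsup\ \overline c(LP)/|LP|\le\kappa_*.
$$

*Proof.* The first assertion follows from superadditivity, since disjoint translates of any fixed parallelepiped fill a fraction $1-o(1)$ of $LP$.

For the second, assume $|P|=1$ and let $\lambda$ now denote the uniform law on $P$. Put $t=L^4$. Let $\lambda_N$ be the empirical measure of $N\sim\operatorname{Poisson}(t)$ uniform points, and put $w_q=W_q(\lambda_N,\lambda)$, with $w_q=0$ if $N=0$. By scaling,
$$
\overline c(LP)/|LP|=t^{-1/2}\,\mathbb E[Nw_2^2],\qquad\underline c(LP)/|LP|=t^{-1/2}\,\mathbb E\,\mathcal B_{P,I}(N\lambda_N,t\lambda).
$$
By (GT) and an affine change of variables, $w_2\le w_4=O_P(t^{-1/4})$, and $t^{-1/2}Nw_4^2$ is bounded in $L^2$.

Take mutually conjugate potentials on $\overline P$ with
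$$
f(z)-g(z')\le|z-z'|^2,\qquad\int f\,d\lambda_N-\int g\,d\lambda=w_2^2,\qquad\int g\,d\lambda=0.
$$
They are uniformly Lipschitz, and $f\le g$. The map $\mathrm{id}+\nabla g/2$ transports $\lambda$ optimally to $\lambda_N$, so $\|\nabla g\|_2=2w_2$. For each smooth $\phi$, Taylor's formula gives
$$
\tfrac12\int\nabla\phi\cdot\nabla g\,d\lambda=\int\phi\,d(\lambda_N-\lambda)+O(w_2^2)=O_P(t^{-1/2}).
$$
Thus $t^{1/4}g$ is bounded in probability in the mean-zero Sobolev space $H^1(P)$, and its inner products with a dense set tend to zero in probability. The embedding into $L^2(P)$ is compact, so
$$
\|g\|_2=o_P(t^{-1/4}).\tag{15}
$$
The Lipschitz bound then gives $\|g\|_\infty=o_P(1)$.

Fix $\eta>0$ and write $\Delta=\operatorname{dist}(\cdot,P^c)$. Choose a $(1/\eta)$-Lipschitz function $\chi$ with values in $[0,1]$, equal to $0$ on $\{\Delta\le2\eta\}$ and to $1$ on $\{\Delta\ge3\eta\}$. Put
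$$
F=\chi f,\qquad G=\chi g+\eta^{-3}\min(1,\Delta/\eta)\,g^2 .
$$
If $\Delta(z')\ge\eta$, then
$$
F(z)-\chi(z')g(z')\le|z-z'|^2+\eta^{-1}|z-z'||g(z')|\le(1+\eta)|z-z'|^2+\eta^{-3}g(z')^2 .
$$
If $\Delta(z')<\eta$, then $G(z')\ge0$, and $F(z)=0$ unless $|z-z'|\ge\eta$. Hence $(F,G)/(1+\eta)$ is admissible on the event $\|g\|_\infty\le\eta^2$, whose probability tends to one.

Integrate the identity
$$
(1-\chi(z))f(z)-(1-\chi(z'))g(z')=(1-\chi(z))(f(z)-g(z'))+(\chi(z')-\chi(z))g(z')
$$
against a $W_4$-optimal coupling of $\lambda_N$ and $\lambda$. Cauchy–Schwarz gives
$$
\int(1-\chi)f\,d\lambda_N-\int(1-\chi)g\,d\lambda\le\lambda_N(\chi<1)^{1/2}w_4^2+\eta^{-1}w_4\|g\|_2 .
$$
Here $\lambda_N(\chi<1)\le C_P\eta+o_P(1)$. Also $(N-t)\int G\,d\lambda=o_P(t^{1/2})$. Together with (15), these estimates yield
$$
(1+\eta)\,t^{-1/2}\mathcal B_{P,I}(N\lambda_N,t\lambda)\ge t^{-1/2}N\big(w_2^2-C_P\sqrt\eta\,w_4^2\big)-o_P(1).
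$$
The left side is nonnegative and the main term on the right is uniformly integrable. So the inequality passes to expectations, with error $o(1)$. Let $t\to\infty$ and then $\eta\to0$. ∎

On $U=(0,1)^4$, define
$$
\underline c_M(t)=\mathbb E\,\mathcal B_{U,M}(\Pi_t,t\lambda),\qquad\overline c_M(t)=\mathbb E\,T_{|\cdot|_M^2}\big(\Pi_t|_U,\Pi_t(U)\lambda|_U\big).
$$
Apply the map $z\mapsto aM^{1/2}z$, where $a^4\sqrt{\det M}=t$. Lemma 7 becomes
$$
\lim_{t\to\infty}\frac{\underline c_M(t)}{\sqrt t}=\kappa_*(\det M)^{1/4},\qquad\limsup_{t\to\infty}\frac{\overline c_M(t)}{\sqrt t}\le\kappa_*(\det M)^{1/4}.\tag{16}
$$
Theorem 1 also gives $\overline c_M(t)\le C\|M\|\sqrt t$.

We prove (9) with $b_*=\kappa_*\int\sqrt r(\det M)^{1/4}d\lambda$ in place of $b$, and identify $\kappa_*$ at the end.

**The microscopic grid.** Fix $\Lambda\ge1$, and choose $\varepsilon=2^{-J}$ with $\Lambda\le n\varepsilon^4<16\Lambda$. Let $Q(z)\in\mathcal D_J$ contain $z$, and put $t_n=n\varepsilon^4r(z)$. Lebesgue differentiation and Poisson approximation of the binomial law give, for almost every $z$:

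> **(P)** After rescaling $Q(z)$ to the unit cube, $n\rho|_{Q(z)}$ is within $o(1)$ of $t_n\lambda|_U$ in total variation. Moreover, $n\rho_n|_{Q(z)}$ can be coupled with $\Pi_{t_n}|_U$ at expected total variation distance $o(1)$.

This rescaling multiplies quadratic costs by $n\varepsilon^{-2}$.

### 5.5 The lower bound

By the theorems of Lusin and Egorov, we can exhaust $Z\cap E\cap\{r>0\}$, up to a null set, by compact sets $K$ with the following properties:

- $A$ is continuous on $K$, so $cI\le A\le(1-c)I$ there for some $c>0$;
- the first-order expansion of $y$ holds uniformly at points of $K$;
- $Z$ has Lebesgue density one uniformly at points of $K$.

Fix such a $K$ and $\eta\in(0,1)$. For each $Q\in\mathcal D_J$ meeting $K$, let $M_Q$ be the value of $M$ at a chosen point of $Q\cap K$. Take any admissible pair for $(\operatorname{int}Q,M_Q)$, and let $(F,G)$ be the sum of these pairs.

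We claim that, uniformly over these pairs, over $h\in H^0$ and over $z,z'\in Z$,
$$
F(z)-G(z')+(1-\eta)(h(z)-h(z'))\le D(z,z')+o(\varepsilon^2).\tag{17}
$$
This is clear if neither point lies in a selected cube. Otherwise one of them is within $2\varepsilon$ of some $z_0\in K$. Let $L$ be a large constant, to be chosen in terms of $K$ and $\eta$.

*Case 1: the other point lies outside $B(z_0,L\varepsilon)$.* Suppose that $z$ is the near point. Write $y(z')-y(z_0)=av$ with $a\ge0$ and $|v|=1$. Monotonicity of $y$ along the ray from $z_0$ to $z'$, and its expansion at distance $L\varepsilon$, give $a\ge cL\varepsilon/2$ for small $\varepsilon$.

Put $w=z_0+4\varepsilon(I-A(z_0))^{-1}v$. Then $v\cdot(x(w)-x(z))\ge4\varepsilon-o(\varepsilon)-2\varepsilon\ge\varepsilon$. By (7),
$$
D(z,z')\ge2(x(w)-x(z))\cdot(y(z')-y(w))\ge2a\varepsilon-C_K\varepsilon^2\ge(cL-C_K)\varepsilon^2 .
$$
If $z'$ is the near point, the same argument applies with $x$ and $y$ exchanged.

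Choose $L$ with $\eta(cL-C_K)\ge1$. By (14), $F(z)-G(z')\le\varepsilon^2\le\eta D(z,z')$. Since $h(z)-h(z')\le D(z,z')$, this proves (17).

*Case 2: both points lie in $B(z_0,L\varepsilon)$.* The matrices $M_Q$ involved equal $M(z_0)+o(1)$. Admissibility, (14) and (12) give
$$
F(z)-G(z')\le|z-z'|^2_{M(z_0)}+o(\varepsilon^2)=D(z,z')+o(\varepsilon^2).
$$
Divide $[z,z']$ into $k$ equal pieces. By the density property, each division point is within $o(\varepsilon)$ of $Z$. Chaining through these nearby points and using (8) gives
$$
|h(z)-h(z')|\le k\big(2L\varepsilon/k+o(\varepsilon)\big)^2.
$$
As $k$ is arbitrary, $h(z)-h(z')=o(\varepsilon^2)$ uniformly. This completes the proof of (17).

Integrating (17) against an optimal coupling and taking suprema gives
$$
\sqrt n\,T_D(\rho_n,\rho)\ge(1-\eta)\sup_{H^0}\mathbb G_n+\sqrt n\,V_n-o(1),\tag{18}
$$
where
$$
V_n=\sum_{Q\cap K\ne\emptyset}\mathcal B_Q,\qquad\mathcal B_Q=\mathcal B_{\operatorname{int}Q,M_Q}(\rho_n,\rho).
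$$
Changing one observation changes $V_n$ by at most $C\varepsilon^2/n$. The Efron–Stein inequality gives $\operatorname{Var}(\sqrt nV_n)\le C\varepsilon^4\to0$.

Next, $\sqrt n\,\mathbb EV_n\ge\int_K\sqrt n\,\varepsilon^{-4}\,\mathbb E\mathcal B_{Q(z)}\,dz$. The functional $\mathcal B$ is monotone and homogeneous in the matrix, and $M_{Q(z)}\to M(z)$. So by (P), the integrand equals $\sqrt{r(z)}\,\underline c_{M(z)}(t_n)/\sqrt{t_n}+o(1)$. Fatou's lemma gives
$$
\liminf_n\sqrt n\,\mathbb EV_n\ge\int_K\sqrt{r(z)}\,\inf_{t\ge\Lambda r(z)}\frac{\underline c_{M(z)}(t)}{\sqrt t}\,dz .
$$
By (16), the right side increases to $\kappa_*\int_K\sqrt r(\det M)^{1/4}d\lambda$ as $\Lambda\to\infty$.

Apply this first with $\mu=\nu$ uniform on a cube and $\varphi=|\cdot|^2/2$, so that $M=I/4$. Since $0\in H^0$, (18), (8) and Theorem 1 show that $\kappa_*<\infty$.

Returning to the general case, take $K$ and $\Lambda$ large and $\eta$ small. We obtain
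$$
\sqrt n\,T_D(\rho_n,\rho)\ge\sup_{H^0}\mathbb G_n+b_*-o_P(1).\tag{19}
$$

### 5.6 The upper bound

Fix $\eta\in(0,1/2]$ and a level $j$. For large $n$ we transport in three steps:
$$
\rho_n\to\rho_n^J\to\rho_n^j\to\rho.
$$

**Fine scales.** Let
$$
U_n=\sum_{Q\in\mathcal D_J}U_Q,\qquad U_Q=T_{D^\eta}\big(\rho_n|_Q,\ \rho_n(Q)\rho(\cdot\mid Q)\big).
$$
As above, $\operatorname{Var}(\sqrt nU_n)\to0$. We have $\sqrt n\,\mathbb EU_n=\int\phi_n\,d\lambda$, where $\phi_n(z)=\sqrt n\,\varepsilon^{-4}\,\mathbb EU_{Q(z)}$.

Condition on the number of points in $Q$ and apply Theorem 1 there. This gives $\mathbb EU_Q\le C\varepsilon^2\sqrt{\rho(Q)/n}$. Hence $\phi_n(z)^2\le C\rho(Q(z))/\varepsilon^4$ and $\int\phi_n^2\,d\lambda\le C$. So the $\phi_n$ are uniformly integrable, and they tend to zero almost everywhere on $\{r=0\}$.

Almost everywhere on $\{r>0\}$, (P) and (12) give
$$
\phi_n(z)=\sqrt{r(z)}\;\overline c_{M(z)+\eta I}(t_n)/\sqrt{t_n}+o(1).
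$$
The reverse Fatou lemma, followed by (16) and dominated convergence, yields
$$
\limsup_{\Lambda\to\infty}\,\limsup_n\sqrt n\,\mathbb EU_n\le b_\eta:=\kappa_*\int\sqrt r\,\det(M+\eta I)^{1/4}\,d\lambda .\tag{20}
$$
Note that $b_\eta\to b_*$ as $\eta\to0$.

**Intermediate scales.** Condition on the counts $N_Q=n\rho_n(Q)$ for $Q\in\mathcal D_j$. Apply Proposition 6 inside each nonempty $Q$, with $\tau=1/N_Q$ and depth $J-j$. The conditional expected cost in $Q$ is at most
$$
C\,\frac{N_Q}n\,4^{-j}\bigg(\frac{4^{J-j}}{N_Q}+\frac{\sum_{R\subset Q}\theta_R\sqrt{\rho(R)|R|}}{\sqrt{N_Q\,\rho(Q)|Q|}}\bigg).
$$
Use $\mathbb E\sqrt{N_Q}\le\sqrt{n\rho(Q)}$ and sum over the $16^j$ cubes. This gives
$$
\sqrt n\,\mathbb EW_2^2(\rho_n^J,\rho_n^j)\le C\big(\Lambda^{-1/2}+\Theta_j(\rho)\big).\tag{21}
$$

**Coarse scales.** Write $\rho_n^j=(1+k_n/\sqrt n)\rho$. For fixed $j$, $\|k_n\|_\infty=O_P(1)$. For a function $k$ with $\int k\,d\rho=0$ and $s>0$ with $s\|k\|_\infty\le1$, put
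$$
\Phi_s(k)=s^{-1}T_{D^\eta}((1+sk)\rho,\rho).
$$
For every $a<\infty$,
$$
\limsup_{s\to0}\ \sup_{\|k\|_\infty\le a}\Big(\Phi_s(k)-\sup_{h\in H^\eta}\int hk\,d\rho\Big)\le0.\tag{22}
$$
To see this, take mutually conjugate optimal potentials on $Z$, with $f(z)-g(z')\le D^\eta(z,z')$ and $f(z_*)=0$. They are uniformly bounded and uniformly Lipschitz, they satisfy $f\le g$, and
$$
0\le s\Phi_s(k)=s\int fk\,d\rho-\int(g-f)\,d\rho .
$$
Thus $\Phi_s(k)\le\int fk\,d\rho$ and $\int(g-f)\,d\rho\le Csa$. Every uniform limit of such pairs as $s\to0$ has $f=g$ on $Z$, and hence $f\in H^\eta$. The Arzelà–Ascoli theorem now gives (22).

Suppose $s\|k_n\|_\infty\le1$, and put $q=1/(s\sqrt n)$, which is less than one for large $n$. Mix an optimal plan for $\Phi_s(k_n)$, with weight $q$, and the identity coupling of $\rho$, with weight $1-q$. The result couples $\rho_n^j$ with $\rho$. Its $D^\eta$-cost is $\Phi_s(k_n)/\sqrt n$, and it moves mass at most $q$.

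**Combining the steps.** Glue the three couplings into a random vector $(Z_0,Z_1,Z_2,Z_3)$, and put $a_i=|Z_i-Z_{i-1}|$. Two applications of (7), then (8) and Young's inequality, give
$$
D(Z_0,Z_3)\le D^\eta(Z_0,Z_1)+\frac3\eta a_2^2+D^\eta(Z_2,Z_3)+2a_1a_3 .
$$
Here $a_1\le2\varepsilon$, $a_3\le2$, and $a_3\neq0$ with probability at most $q$. So on the event $s\|k_n\|_\infty\le1$,
$$
\sqrt n\,T_D(\rho_n,\rho)\le\sqrt n\,U_n+\frac3\eta\sqrt n\,W_2^2(\rho_n^J,\rho_n^j)+\Phi_s(k_n)+\frac{8\varepsilon}s .
$$

Given an error tolerance and a probability tolerance, choose the parameters in this order:

1. Choose $\eta$ small, using (11) and $b_\eta\to b_*$.
2. Choose $j$ and $\Lambda$ large, using (10), (20) and (21).
3. Choose $s$ small, using (22) and the tightness of $\|k_n\|_\infty$.

Letting $n\to\infty$ gives
$$
\sqrt n\,T_D(\rho_n,\rho)\le\sup_{H^0}\mathbb G_n+b_*+o_P(1).
$$
Together with (19) and (13), this proves Theorem 3 with $\kappa_*$ in place of $\kappa$.

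Finally, take $\mu=\nu$ uniform on $[0,1]^4$. Then $\mathcal S$ consists of constants, because a function with increments $O(|x-x'|^2)$ on a cube is constant. So $\sqrt n\,W_2^2(\mu_n,\mu)\to\kappa_*$ in probability. This sequence is bounded in $L^2$ by (GT) with $q=4$, so its means converge to $\kappa_*$ as well. Hence $\kappa_*=\kappa$. ∎
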